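# Higher direct images of polarized log Hodge structures over an arbitrary base

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kato, Nakayama and Usui expect that logarithmic variations of polarized Hodge structure are stable under higher direct images by projective, log smooth, saturated, vertical morphisms. They proved this for relative curves with constant coefficients. We prove it in every relative dimension, for all coefficients, over every fs log analytic base, and with "projective" weakened to "Kähler". The main tool is a Hodge theorem on the singular fibre, which need not be smoothable.

## 1. Introduction

A *log space* is a Hausdorff fs log complex analytic space. LVPH stands for logarithmic variation of polarized Hodge structure (see §2.3).

In [KNU], Kato, Nakayama and Usui introduce log $C^\infty$ functions and prove a log Poincaré lemma and a de Rham theorem for them. The intended application is the following statement [KNU, 5.1.1].

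**Conjecture.** Let $f:X\to Y$ be a projective, log smooth, saturated and vertical morphism of log spaces, and let $H$ be an LVPH of weight $w$ on $X$. Then $R^mf^{\log}_*H_{\mathbb Z}$ underlies an LVPH of weight $w+m$ on $Y$.

To my knowledge, the best previous results are the following cases, all for projective $f$.

* $Y$ is log smooth over $\mathbb C$: Kato–Matsubara–Nakayama [KMN].
* $H$ is constant and $Y$ has log rank at most one: Fujisawa–Nakayama [FN1]. For constant $H$ they also prove Hodge–de Rham degeneration and the Lefschetz decomposition over any base. See also [IKN].
* $H$ is constant and the fibres are curves: [KNU, Proposition 5.2.1].
* $H$ is constant and $f$ is semistable, so that both log structures are free: Fujisawa–Nakayama [FN2], using [Fu].

The general case does not follow formally from the case of log rank one. An example of Kato [FN2, 4.5] shows that positivity cannot be tested on standard log points. An extension to the Kähler setting is suggested in [FN1] and [FN2].

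### The result

On a reduced analytic space, $\mathbb R$ has the resolution
$$\mathcal O\xrightarrow{\,-2\,\mathrm{Im}\,}C^\infty_{\mathbb R}\longrightarrow C^\infty_{\mathbb R}/\mathrm{Im}\,\mathcal O. \tag{1}$$
A *Kähler class* is the class in $H^2(-,\mathbb R)$ of a section of the last sheaf given locally by strictly plurisubharmonic functions $\varphi$. Smoothness and plurisubharmonicity refer to local embeddings in affine space. On a manifold this is the class of $i\partial\bar\partial\varphi$.

A *relative Kähler class* for $f$ is a section $\kappa$ of $R^2f_*\mathbb R$ that vanishes in $R^2f_*\mathcal O_X$ and is Kähler on every fibre. The first Chern class of a relatively ample line bundle is an example.

Write $\Omega^r$ for the sheaf of relative log $r$-forms. Put $\mathrm{DR}=(\Omega^\bullet\otimes H_{\mathcal O},\nabla)$, filtered by $F^p\mathrm{DR}^r=\Omega^r\otimes F^{p-r}$.

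**Theorem 1.** *Let $f:X\to Y$ be a proper, log smooth, saturated and vertical morphism of log spaces, of pure relative dimension $n$, with a relative Kähler class $\kappa$. Let $H$ be a real LVPH of weight $w$ on $X$, with polarization $S$. Put $\mathbb V_m=R^mf^{\log}_*H_{\mathbb R}$.*

1. *The sheaves $R^mf_*\mathrm{gr}^p_F\mathrm{DR}$ are locally free and commute with base change. The Hodge–de Rham spectral sequence degenerates at $E_1$.*
2. *The map $\kappa^j:\mathbb V_{n-j}\to\mathbb V_{n+j}$ is an isomorphism for every $j\ge0$.*
3. *$(\mathbb V_m,R^mf_*\mathrm{DR},F,S_m)$ is an LVPH of weight $w+m$ on $Y$.*

*Here $S_m$ makes the Lefschetz decomposition orthogonal, and*
$$S_m(\kappa^ju,\kappa^jv)=(-1)^{k(k-1)/2}\,\mathrm{tr}\big(\kappa^{n-k}S(u\cup v)\big)$$
*for primitive $u,v$ of degree $k=m-2j$, where $0\le j\le n-k$.*

If $H$ is integral and $\kappa$ is rational, then $S_m$ is rational. So the Conjecture holds. We also obtain the statement conjectured in [FN1, Remark 2.6.1].

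**Corollary 2.** *Let $f:X\to Y$ be projective, log smooth, exact and vertical. Then $R^mf^{\log}_*\mathbb Z$, with the filtration and pairing of [FN1, §2], is a polarized log Hodge structure on the Kummer étale site of $Y$, whatever the log rank of $Y$.*

A mixed statement for non-vertical morphisms is also proposed in [KNU, 5.1.1]. We do not treat it.

### The method

Over a log point, $X$ has local smoothings that need not glue. Their nearby fibres do agree up to exponentially small errors. We work with sequences of forms on these local fibres, of polynomial growth, modulo rapidly decreasing sequences. These form sheaves on $X$, and the Kähler identities hold in them exactly. We then prove a Hodge theorem for these sheaves.

The plan of using log $C^\infty$ harmonic forms is due to [KNU], and Proposition 4 is modelled on their Theorems 3.5.1–3.5.2. The construction "moderate modulo negligible" comes from Robinson's asymptotic numbers and Colombeau's algebras; see [TV].

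## 2. Preliminaries

Monoids are written additively. We write $T_Q$ for the toric variety of a monoid $Q$, and $z^\mu$ for the monomial of $\mu\in Q^{\rm gp}$.

### 2.1. The morphism

We use the following known facts about $f$ as in Theorem 1.

**(a)** The map $f$ is flat with reduced fibres, and its strict locus is dense in each fibre. For $x\in X$, the map $P=\overline M_{Y,f(x)}\to Q=\overline M_{X,x}$ is injective, and $Q^{\rm gp}/P^{\rm gp}$ is free ([Ts1], [KNU, §2.1]). Verticality says that every element of $Q$ is a summand of an element of $P$.

**(b)** The sheaves $\mathbb V_m$ are local systems of finite rank [KaN]. The fibres of $f^{\log}$ are compact oriented topological $2n$-manifolds. There is a trace map $\mathrm{tr}:R^{2n}f^{\log}_*\mathbb Z\to\mathbb Z$, which is the usual integral on classes compactly supported in the strict locus [NO, §5].

**(c)** The map $(f^{\log})^{-1}\mathcal O_Y^{\log}\to\mathcal O_X^{\log}\otimes\Omega^\bullet$ is a quasi-isomorphism [Og, V, Theorem 3.3.4].

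**(d)** Each fibre is Cohen–Macaulay with dualizing sheaf $\Omega^n$ (cf. [Ts2, Theorem 2.21]). So Serre duality [RR] holds on it with this sheaf.

To see (d) in the analytic setting, pull back to a standard log point. Since $f$ is saturated, this changes neither the underlying fibre nor $\Omega^n$. The fibre is then locally the reduced boundary of a toric variety, times a smooth factor, and it is a principal divisor. Toric varieties are Cohen–Macaulay. By adjunction, the dualizing sheaf is generated by the residue of the invariant top form, which is a generator of $\Omega^n$. These identifications are the canonical one on the dense strict locus, so they glue.

### 2.2. The comparison isomorphism

We recall the construction (cf. [IKN, §6]). There are natural maps
$$\mathcal O_Y^{\log}\otimes_{\mathbb R}\mathbb V_m\longrightarrow R^mf^{\log}_*(\mathcal O_X^{\log}\otimes\mathrm{DR})\longleftarrow\mathcal O_Y^{\log}\otimes_{\mathcal O_Y}R^mf_*\mathrm{DR}. \tag{2}$$
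Both are isomorphisms. For the first, use (c).

For the second, take $\tilde o\in Y^{\log}$ over $o\in Y$. Let $Z$ be its fibre, with projection $\tau:Z\to X_o$. A fibre $\tau^{-1}(x)$ is a torus $(S^1)^a$. On it $\mathcal O_X^{\log}$ is locally constant with stalk
$$(\mathcal O^{\log}_{Y,\tilde o}\otimes_{\mathcal O_{Y,o}}\mathcal O_{X,x})[\zeta_1,\dots,\zeta_a],$$
and monodromy translates the $\zeta_j$ by multiples of $2\pi i$. For every complex vector space $M$,
$$H^0\big(\mathbb Z^a,M[\zeta]\big)=M,\qquad H^j\big(\mathbb Z^a,M[\zeta]\big)=0\quad(j>0). \tag{3}$$
Now apply proper base change, using that $\mathcal O^{\log}_{Y,\tilde o}$ is free over $\mathcal O_{Y,o}$.

By faithful flatness, the coherent sheaf $R^mf_*\mathrm{DR}$ is locally free of rank $b_m=\operatorname{rank}\mathbb V_m$.

### 2.3. Log Hodge structures

See [KU, Chapter 2] and [KNU, §§4.1–4.2]. The data of $H$ are a local system $H_{\mathbb R}$ on $X^{\log}$, a nondegenerate $(-1)^w$-symmetric form $S$ on it, a vector bundle $H_{\mathcal O}$ filtered by subbundles $F^p$, and an isomorphism $\mathcal O_X^{\log}\otimes H_{\mathbb R}\cong\mathcal O_X^{\log}\otimes H_{\mathcal O}$.

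Choose a chart $Q=\overline M_{X,x}$ at $x$, and put $\mathbf z(\mu)=(2\pi i)^{-1}\log z^\mu$. Near $x$,
$$H_{\mathcal O}=e^{N(\mathbf z)}(\mathcal O_X\otimes V),\qquad F=e^{N(\mathbf z)}\Psi. \tag{4}$$
Here $V$ is a stalk of $H_{\mathbb R}$ and $\Psi$ is a holomorphic family of flags in $V_{\mathbb C}$. The logarithm of monodromy $N$ is a linear map from $\mathrm{Hom}(Q^{\rm gp},\mathbb R)$ to commuting nilpotent infinitesimal isometries of $(V,S)$.

These data form an LVPH when three conditions hold.

* *Orthogonality:* $S(F^p,F^q)=0$ for $p+q>w$.
* *Transversality:* $\nabla F^p\subset\omega^1_X\otimes F^{p-1}$, where $\omega^1_X$ denotes absolute log forms.
* *Positivity:* at each $x$, the flag $e^{iN(y)}\Psi(x)$ is a Hodge structure polarized by $S$ whenever $y(\mu)$ is sufficiently large for all $\mu\in Q\smallsetminus0$.

We also use the norm estimate of [CKS, Theorem 5.21] and [Ka].

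**(N)** Let $(N_1,\dots,N_k;F_0)$ generate a nilpotent orbit, and fix a norm $|\cdot|$. There are constants $C$ and $c_*\ge1$ with the following property. Suppose $c_1\ge\dots\ge c_k\ge c_*$ and $v\in\bigcap_jW_{l_j}(N_1+\dots+N_j)$, with weight filtrations centred at $0$. Then the Hodge norm at $e^{i\sum c_jN_j}F_0$ satisfies
$$\|v\|^2\le C|v|^2\prod_j(c_j/c_{j+1})^{l_j},\qquad c_{k+1}=1.$$

## 3. Asymptotic forms

In §§3–6, $Y$ is a log point and $X$ is connected. Identify $Y$ with the origin of $T_P$, where $P$ is sharp. Fix a finite set $P_0$ of nonzero generators of $P$.

Call a sequence $y_\nu\in\mathrm{Hom}(P^{\rm gp},\mathbb R)$ *admissible* if, for some $\ell\ge1$,
$$\nu\le y_\nu(\mu)\le\nu^\ell\qquad(\mu\in P_0,\ \nu\gg0).$$
Such sequences exist. Fix one, and define $t_\nu\in T_P$ by $z^\mu(t_\nu)=e^{-2\pi y_\nu(\mu)}$.

Fix a nonprincipal ultrafilter on $\mathbb N$. "Almost all" refers to it, and sequences need only be defined for almost all $\nu$. A sequence of complex numbers $c_\nu$ is *moderate* if, for some $k$, we have $|c_\nu|\le\nu^k$ for almost all $\nu$. It is *negligible* if, for each $k$, we have $|c_\nu|\le\nu^{-k}$ for almost all $\nu$.

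Moderate sequences modulo negligible ones form a field $K=K_{\mathbb R}[i]$. The field $K_{\mathbb R}$ is ordered: a class is positive exactly when, for some $k$, its real representatives are at least $\nu^{-k}$ for almost all $\nu$.

### 3.1. Models

Let $x\in X$, $Q=\overline M_{X,x}$ and $a=\operatorname{rank}Q^{\rm gp}/P^{\rm gp}$. A neighbourhood $U$ of $x$ is the fibre over $Y$ of a neighbourhood $\mathcal U$ of the origin in $T_Q\times\mathbb C^{n-a}$; see the proof of [KNU, Theorem 2.2.1]. We call $\mathcal U$ a *model centred at $x$*.

Let $\xi$ be the coordinate on $\mathbb C^{n-a}$. We take $\mathcal U$ so small that $|\xi|<1$ and $|z^\mu|<1$ for $\mu\in Q\smallsetminus0$. The ideal $I$ of $U$ is generated by the $z^\mu$ with $\mu\in P_0$. For $\mathcal W\subset\mathcal U$, let $\mathcal W_\nu$ be its fibre over $t_\nu$.

Lift a basis of $Q^{\rm gp}/P^{\rm gp}$ to $\mu_1,\dots,\mu_a$, and put
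$$\zeta=(\log z^{\mu_1},\dots,\log z^{\mu_a},\xi).$$
The $d\zeta_j$ form a basis of the relative log $1$-forms. We record two properties.

**(M1)** By verticality, each $z^\mu$ is invertible on $\mathcal U_\nu$, and $\log|z^\mu|=O(\nu^\ell)$ there. So $\zeta$ embeds $\mathcal U_\nu$ as an open subset of $(\mathbb C/2\pi i\mathbb Z)^n$, on which $\mathrm{Re}\,\zeta=O(\nu^\ell)$.

**(M2)** Translations in $\zeta$ come from a holomorphic action of $\mathbb C^n$ on $T_Q\times\mathbb C^{n-a}$ over $T_P$. Hence, locally on $\mathcal U$, the $\zeta$-derivatives of a smooth function are bounded independently of $\nu$, and those of a section of $I$ are $O(e^{-\nu})$. Also, if $\mathcal W'\Subset\mathcal W$ are open, then $\mathcal W_\nu$ contains the $\delta$-neighbourhood of $\mathcal W'_\nu$ for some $\delta>0$ independent of $\nu$.

**Lemma 3.** *Let $\mathcal U,\mathcal U'$ be models containing a point $x\in X$. There is an isomorphism of germs of log spaces $(\mathcal U',x)\to(\mathcal U,x)$ over $T_P$ that is the identity on $X$. Two such isomorphisms differ by an automorphism $\zeta\mapsto\zeta+g$ with all $g_j\in I$.*

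*Proof.* Lift $z^{\mu_j}|_X\in M^{\rm gp}_{X,x}$ and $\xi_j|_X$ to $\mathcal U'$. Since $X\to\mathcal U'$ is strict, the lifts define a strict morphism of germs over $T_P$. It is the identity on central fibres, so it is surjective on cotangent spaces, and hence a closed embedding. Both germs are reduced and irreducible of the same dimension, so it is an isomorphism.

The last assertion holds because the kernel of $M^{\rm gp}_{\mathcal U,x}\to M^{\rm gp}_{X,x}$ is $1+I$. ∎

### 3.2. The sheaves

Call a sequence of smooth forms on $\mathcal W_\nu$ moderate, or negligible, if each of its $C^r$ norms in the coordinates $\zeta$ is so. Sheafify the presheaf of moderate sequences modulo negligible ones. The resulting sheaf on $\mathcal U$ is supported on $U$.

An isomorphism as in Lemma 3 changes the frame $d\zeta$ by an invertible holomorphic matrix, so it preserves both notions. An automorphism $\zeta\mapsto\zeta+g$ as in Lemma 3 acts trivially on the quotient, by (M2) and the mean value theorem.

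The local sheaves therefore glue canonically. We get a sheaf of $K$-algebras $\mathcal A^\bullet=\bigoplus\mathcal A^{r,s}$ on $X$, with conjugation and with differential $d=\partial+\bar\partial$. Put $\mathcal A=\mathcal A^0$. By partitions of unity on $\mathcal U$, a section has a representing sequence near any compact subset of $U$.

**(A1)** A moderate sequence with negligible $L^2$ norms represents zero. To see this, apply on the $\delta$-balls of (M2) the interpolation inequality $\|g\|_{C^r}^2\le C\|g\|_{L^2}\|g\|_{C^{r'}}$, valid for large $r'$.

**(A2)** Lifting to a model and restricting to $\mathcal U_\nu$ defines maps
$$\Omega^\bullet\to\mathcal A^{\bullet,0},\qquad\log|\cdot|:M_X^{\rm gp}\to\mathcal A,\qquad C^\infty_X\to\mathcal A.$$
The first two are well defined by (M1) and (M2). For the third, Łojasiewicz's inequality places $\mathcal U_\nu$ locally within distance $O(e^{-c\nu})$ of $X$, for some $c>0$. So a smooth function vanishing on $X$ represents zero, by (A1). In particular, all $\mathcal A$-modules are fine.

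**(A3)** There is a $K$-linear integral $\int:H^0(X,\mathcal A^{2n})\to K$ that vanishes on exact forms. For a form supported in one model, choose a representative supported in a fixed compact subset of $\mathcal U$ and integrate over $\mathcal U_\nu$. The volumes are moderate by (M1), so the choice of representative does not matter. In general use a partition of unity. Independence of the models follows from Lemma 3 and change of variables.

### 3.3. The Poincaré lemma

Put
$$\mathcal V=\mathcal A\otimes_{\mathcal O_X}H_{\mathcal O},\qquad\mathcal E^\bullet=(\mathcal A^\bullet\otimes_{\mathcal A}\mathcal V,\nabla),\qquad E^\bullet=H^0(X,\mathcal E^\bullet).$$

Let $\tilde o\in Y^{\log}$ be the point where all $z^\mu$ have argument zero. Let $\tau:Z\to X$ be its fibre, and put $V_m=H^m(Z,H_{\mathbb R})$ and $\mathcal B=\mathcal O^{\log}_{Y,\tilde o}$. Specializing (2) along $\log z^\mu\mapsto-2\pi y(\mu)$ gives isomorphisms
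$$\iota(y):H^m(X,\mathrm{DR})\to V_{m,\mathbb C}.$$
By the first formula in (4), applied on $Y$, we have $\iota(y)=e^{iN_Y(y)}\iota(0)$, where $N_Y$ is the logarithm of monodromy of $\mathbb V_m$. This is polynomial in $y$, so it can be evaluated at the $K_{\mathbb R}$-point $y_\infty=[y_\nu]$.

Map $\mathcal B$ to $K$ by $\log z^\mu\mapsto-2\pi y_\infty(\mu)$, and define on $Z$
$$\mathcal A^{\log}=\mathcal O_X^{\log}|_Z\otimes_{\mathcal B\otimes\tau^{-1}\mathcal O_X}\tau^{-1}\mathcal A.$$
Conjugation extends to $\mathcal A^{\log}$ by $\overline{\log g}=2\log|g|-\log g$ for $g\in M_X^{\rm gp}$. The stalks over $x$ are polynomial rings $\mathcal A_x[\theta_1,\dots,\theta_a]$, where $\theta_j=\mathrm{Im}\,\zeta_j$ in a model centred at $x$. By (3),
$$\mathcal E^\bullet\cong R\tau_*\big(\mathcal A^{\log}\otimes_{\mathcal A}\mathcal A^\bullet\otimes_{\mathbb R}H_{\mathbb R}\big), \tag{5}$$
term by term. This gives $\mathcal E^\bullet$ a conjugation commuting with $\nabla$.

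**Proposition 4.** *The complex $\mathcal A^{\log}\otimes\mathcal A^\bullet$ resolves the constant sheaf $K$ on $Z$. Hence*
$$H^m(E^\bullet,\nabla)\cong K\otimes_{\mathbb R}V_m,$$
*compatibly with conjugation and products. The natural map $K\otimes_{\mathbb C}H^m(X,\mathrm{DR})\to H^m(E^\bullet,\nabla)$ corresponds to $\iota(y_\infty)$, and so is bijective. For constant coefficients, $\int$ corresponds to $\mathrm{tr}$.*

*Proof.* In a model centred at $x$, consider the neighbourhoods $\mathcal W$ defined by $|\xi|<\varepsilon$ and $|z^\mu|<\varepsilon$, with $\mu$ running over nonzero generators of $Q$. Then $\mathcal W_\nu$ is the product of the torus with coordinates $\theta$ and a convex set of moderate diameter. It is nonempty for large $\nu$, because the flat map $\mathcal U\to T_P$ is open.

Contract the convex set radially to one of its points. Then use a fixed homotopy between the identity and averaging on the de Rham complex of the torus. Both homotopy operators preserve moderate sequences and negligible sequences. So the exterior algebra $K[d\theta]$ includes quasi-isomorphically in $\mathcal A_x^\bullet$.

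Filtering by degree in $\theta$ shows that $K[\theta,d\theta]\to\mathcal A_x^\bullet[\theta]$ is a quasi-isomorphism. Its source is the polynomial de Rham complex, which resolves $K$.

The isomorphism on cohomology now follows from (5) and fineness. The natural map $(\mathcal O_X^{\log}\otimes\mathrm{DR})|_Z\to\mathcal A^{\log}\otimes\mathcal E^\bullet$ is linear over $\mathcal B\to K$ and compatible with both arrows of (2). This gives the assertion about $\iota(y_\infty)$.

Finally, $Z$ is connected, so $H^{2n}(Z,\mathbb C)$ is a line. Over the strict locus, $\tau$ is a homeomorphism and the ordinary de Rham complex maps to $\mathcal A^\bullet$. Both $\int$ and $\mathrm{tr}$ take the value $1$ on an ordinary bump form of integral $1$ supported there. ∎

## 4. Metrics

### 4.1. The coefficients

We extend $H$ to the local fibres, keeping positivity but not requiring exact transversality.

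**Proposition 5.** *Each $x\in X$ is the centre of a model on which $(\mathcal V,\nabla,S,F)$ and its conjugation are represented by real flat bundles on $\mathcal U_\nu$ with holomorphic filtrations that are polarized Hodge structures at every point. The Hodge projectors, the Hodge metric and its inverse are moderate.*

*Proof.* Use (4). Let $F_0=\Psi(x)$ and $\sigma=\mathrm{Hom}(Q,\mathbb R_{\ge0})$. Let $\mathfrak g$ be the Lie algebra of $\mathrm{Aut}(V_{\mathbb C},S)$.

The Deligne splitting of the limit mixed Hodge structure of the nilpotent orbit $(N(\sigma),F_0)$ gives a grading $\mathfrak g=\bigoplus\mathfrak g_r$ with
$$F_0^p\mathfrak g=\bigoplus_{r\ge p}\mathfrak g_r,\qquad N(\sigma)\subset\mathfrak g_{-1};$$
see [CK, §2]. Near $x$, write $\Psi=e^\Gamma F_0$, where $\Gamma$ is holomorphic with values in $\bigoplus_{r<0}\mathfrak g_r$ and $\Gamma(x)=0$. Expand
$$\Gamma=\sum_{\mu\in Q,\ z^\mu\notin I}\Gamma_\mu(\xi)z^\mu.$$
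This series converges absolutely near $x$ in $\mathcal U$. We use it to extend $\Gamma$ to $\mathcal U$.

*Step 1.* Following an argument of Cattani and Kaplan [CK, §2], we show that
$$[\Gamma_\mu,N(h)]=0\qquad\text{if }h\in\sigma\text{ and }h(\mu)=0. \tag{6}$$
Let $Q'$ be the face generated by $\mu$. Since $z^\mu\notin I$ and $X$ is reduced, $Q'\cap P=0$. So the stratum $T_{Q'}\times\mathbb C^{n-a}$ lies in $X$ near $x$.

As $h$ vanishes on $Q'$, transversality on this stratum gives $e^{-\mathrm{ad}\,\Gamma}N(h)\in F_0^{-1}\mathfrak g$. But $e^{-\mathrm{ad}\,\Gamma}N(h)-N(h)$ lies in $\bigoplus_{r\le-2}\mathfrak g_r$, so it is zero. Thus $\Gamma$ commutes with $N(h)$ on the stratum. Comparing Taylor coefficients gives (6).

*Step 2.* On the part of $\mathcal U$ with trivial log structure, write $\mathbf z=\mathbf x+i\mathbf y$. Let $h_1,\dots,h_k$ be integral generators of $\sigma$. Near $x$ we can write $\mathbf y=\sum c_jh_j$ with all $c_j\ge c_*$. After one of finitely many reorderings, $c_1\ge\dots\ge c_k$.

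Given $\mu$, let $l$ be the first index with $h_l(\mu)\ne0$, and let $l=k+1$ if $\mu=0$. Then $c_l\le1+\mathbf y(\mu)$. Put $v=\mathrm{Ad}(e^{iN(\mathbf y)})\Gamma_\mu$. By (6),
$$v=\mathrm{Ad}\big(e^{i\sum_{j\ge l}c_jN(h_j)}\big)\Gamma_\mu,$$
and $v$ commutes with $N(h_j)$ for $j<l$. In particular, $v\in W_0(\mathrm{ad}\,N(h_1+\dots+h_j))$ for $j<l$.

Apply (N) to $\mathrm{End}\,V$. For the Hodge norm at $e^{iN(\mathbf y)}F_0$ we get
$$\|v\|\le C(1+\mathbf y(\mu))^C|\Gamma_\mu(\xi)|,$$
with $C$ independent of $\mu$. Since $|z^\mu|=e^{-2\pi\mathbf y(\mu)}$, the element $\widetilde\Gamma=\mathrm{Ad}(e^{iN(\mathbf y)})\Gamma$ satisfies
$$\|\widetilde\Gamma\|\le C'\sum_\mu|\Gamma_\mu(\xi)|e^{-\pi\mathbf y(\mu)}.$$
The right side tends to $0$ at $x$, by dominated convergence and $\Gamma_0(0)=0$.

The period domain is open in its compact dual and homogeneous under $\mathrm{Aut}(V,S)$. So, after shrinking $\mathcal U$, the flag
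$$e^{iN(\mathbf y)}e^\Gamma F_0=e^{\widetilde\Gamma}e^{iN(\mathbf y)}F_0 \tag{7}$$
is a polarized Hodge structure, with Hodge norm within a factor $2$ of that of $e^{iN(\mathbf y)}F_0$.

*Step 3.* On $\mathcal U_\nu$, take the flat bundle defined by $V$ and $N$, with filtration $e^{N(\mathbf z)}e^\Gamma F_0$. It represents the given structures on $\mathcal V$.

In the single-valued real frame $e^{N(\mathbf x)}V$, the filtration is (7). The change of frame $e^{iN(\mathbf y)}$, the matrix $\Phi=e^{iN(\mathbf y)}e^\Gamma$, and their inverses are moderate by (M1) and (M2). By (N) and Step 2, the Hodge metric has moderate supremum norm. So does its inverse, because $S$ identifies the metric with its dual. Hence the Hodge projectors have moderate supremum norm.

To bound derivatives, consider
$$\Phi\oplus\overline\Phi:F_0^p\oplus\overline{F_0^{w+1-p}}\to V_{\mathbb C}.$$
This matrix is moderate, and its inverse has moderate supremum norm by the bound on the projectors. Differentiating the inverse shows that it is moderate in every $C^r$. The projectors and the metric are polynomials in these matrices, their inverses and conjugates. ∎

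It follows that, globally on $X$,
$$\mathcal V=\bigoplus_{p+q=w}\mathcal V^{p,q},\qquad\mathcal V^{p,q}=F^p\cap\overline{F^q}.$$
The Hodge metric on $\mathcal V$ is $i^{p-q}S(u,\bar v)$ on $\mathcal V^{p,q}$.

### 4.2. The Kähler form

Cover $X$ by finitely many models $\mathcal U_\alpha$ as in Proposition 5. A *cutoff* is a real smooth function with compact support in a model. Choose cutoffs $\chi_\alpha$ with $\sum\chi_\alpha^2=1$ on $X$. In a model, put $\beta=i\sum d\zeta_j\wedge d\bar\zeta_j$.

**Proposition 6.** *There is a closed real form $\omega\in H^0(X,\mathcal A^{1,1})$ of class $\kappa$ that is locally represented by Kähler forms $\omega_\nu\ge c\,\nu^{-2\ell-1}\beta$, with $c>0$.*

*Proof.* The local potentials $\varphi$ of $\kappa$ define a global form $\omega_0=i\partial\bar\partial\varphi$, by (A2). Its class is $\kappa$, because the maps $\mathrm{Re}$, $\frac i2(\bar\partial-\partial)$ and $i\partial\bar\partial$ form a morphism from (1) to $\mathcal A^\bullet$ extending $\mathbb R\to\mathcal A$. Put
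$$\psi=\sum_{\alpha,j}\chi_\alpha^2(\mathrm{Re}\,\zeta_{\alpha,j})^2,\qquad\omega=\omega_0+\nu^{-2\ell-1}i\partial\bar\partial\psi.$$

Near a point of $X$, identify the relevant models by Lemma 3 and embed them in affine space. Let $\gamma$ be the Euclidean Kähler form. Extend $\varphi$ to a strictly plurisubharmonic function, so that $\omega_0\ge c\gamma$.

Each $\rho=\mathrm{Re}\,\zeta_{\alpha,j}$ is pluriharmonic and $O(\nu^\ell)$ on $\mathcal U_\nu$. For $\chi=\chi_\alpha$, Cauchy–Schwarz gives
$$\begin{aligned}i\partial\bar\partial(\chi^2\rho^2)&=2\chi^2\,i\partial\rho\wedge\bar\partial\rho+4\chi\rho\,(i\partial\chi\wedge\bar\partial\rho+i\partial\rho\wedge\bar\partial\chi)+\rho^2\,i\partial\bar\partial(\chi^2)\\&\ge\chi^2\,i\partial\rho\wedge\bar\partial\rho-C\nu^{2\ell}\gamma.\end{aligned}$$
Now $\partial\rho=\frac12d\zeta_{\alpha,j}$, and the frames $d\zeta_\alpha$ are uniformly equivalent. Summing gives $i\partial\bar\partial\psi\ge c\beta-C\nu^{2\ell}\gamma$. For large $\nu$, the negative term in $\omega$ is absorbed by $\omega_0$. ∎

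## 5. The Hodge theorem

The form $\omega$ and the Hodge metric define a $K$-valued Hermitian form on $E=\bigoplus E^m$:
$$\langle u,v\rangle=\int(u,v)\,\omega^n/n!.$$
It is positive definite. Indeed, $\langle u,u\rangle=\sum\langle\chi_\alpha u,\chi_\alpha u\rangle$, and each term is nonnegative. If a term vanishes, then $\chi_\alpha u=0$, by (A1) and the lower bounds on the metrics.

Differential operators have formal adjoints, given by the usual local formulas. Put $\Delta=\nabla\nabla^*+\nabla^*\nabla$ and $\mathcal H=\ker\Delta$. By positivity, $\mathcal H=\ker\nabla\cap\ker\nabla^*$, and $\mathcal H$ injects into $H^*(E,\nabla)$. So $\dim_K\mathcal H<\infty$ by Proposition 4.

**Theorem 7.** $E=\mathcal H\oplus\Delta E$.

*Proof.* The two spaces are orthogonal, so we must show that they span $E$. We transfer the problem to operators on flat tori.

*Step 1: tame operators.* Let
$$\mathbb T_\nu=\big(\mathbb C/(2\pi i\mathbb Z+\nu^{\ell+1}\mathbb Z)\big)^n.$$
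By (M1), every $\mathcal U_{\alpha,\nu}$ is an open subset of $\mathbb T_\nu$ for large $\nu$. Let $\mathbb E_\alpha$ be the space of moderate modulo negligible sequences in $C^\infty(\mathbb T_\nu,\mathbb C^M)$, where $M$ is the total rank of $\mathcal E^\bullet$. The volumes are moderate and the injectivity radii are bounded below. So the Sobolev norms $\|\cdot\|_s$ may be used in place of the $C^r$ norms.

Choose an orthonormal frame on $\mathcal U_{\alpha,\nu}$ by Gram–Schmidt, and divide it by the square root of the volume density. By §4, this is a locally moderate change of frame with locally moderate inverse. It identifies sections of $\mathcal E^\bullet$ compactly supported in $U_\alpha$ with elements of $\mathbb E_\alpha$, and it turns $\langle\,,\rangle$ into the flat $L^2$ product. Put $\mathbb E=\bigoplus\mathbb E_\alpha$, and define
$$j:E\to\mathbb E,\quad ju=(\chi_\alpha u)_\alpha,\qquad j^*(v_\alpha)=\sum\chi_\alpha v_\alpha.$$
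These maps are adjoint, and $j^*j=1$.

Say that a sequence of operators on $\mathbb T_\nu$ has *order at most $r$* if, for each $s\in\mathbb Z$, its norms $H^{s+r}\to H^s$ are finite and moderate. Call it *tame* if this holds for some $r$, and *smoothing* if it holds for all $r$. Use the same words for the induced operators on $\mathbb E$. Call an operator $A$ on $E$ tame, or smoothing, if $jAj^*$ is so. Tame operators form an algebra stable under adjoints. Smoothing operators form a two-sided ideal in it, also stable under adjoints.

Consider the operation that cuts off an element of $\mathbb E_\alpha$ to a compact subset of $U_\alpha\cap U_{\alpha'}$ and views it in $\mathbb E_{\alpha'}$. By Lemma 3 and a partition of unity, it is a finite sum of pullbacks by isomorphisms of models, each multiplied by a moderate compactly supported matrix. The adjoint of such a term has the same form. So this operation has order at most $0$, by the chain rule for $s\ge0$ and by duality for $s<0$.

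It follows that if $A$ is tame, or smoothing, on $\mathbb E_\alpha$, and $\chi,\chi'$ are cutoffs in $\mathcal U_\alpha$, then $\chi'A\chi$ is tame, or smoothing, on $E$. In particular, $1$ and $\Delta$ are tame.

*Step 2: a parametrix.* Fix $\alpha$. Choose cutoffs $\chi'_\alpha$ and $\eta$, with $\chi'_\alpha=1$ near $\operatorname{supp}\chi_\alpha$ and $\eta=1$ near $\operatorname{supp}\chi'_\alpha$. Near $\operatorname{supp}\eta$, represent $\Delta$ by the Laplacians $\Delta_\nu$ of representing metrics. Put
$$L=\eta\Delta_\nu\eta+(1-\eta)\Delta_{\rm flat}(1-\eta).$$
This is a nonnegative self-adjoint operator on $\mathbb T_\nu$ with moderate coefficients. Its principal symbol is scalar, and its ellipticity constant has moderate inverse.

Let $C_\nu$ denote moderate constants. Integration by parts gives $\|u\|_1^2\le C_\nu\langle(1+L)u,u\rangle$. Applying this to derivatives of $u$ and using induction gives
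$$\|u\|_{s+1}\le C_\nu\|(1+L)u\|_{s-1}\qquad(s\ge0).$$
Hence $\|u\|_s$ and $\|(1+L)^{s/2}u\|_0$ are equivalent up to moderate factors, for $s\ge0$ and then, by duality, for all $s\in\mathbb Z$.

Let $\Pi$ be the spectral projector of $L$ for $[0,1]$, and put $G_\alpha=L^{-1}(1-\Pi)$. Then $\Pi$ is smoothing, while $G_\alpha$ and $(1+L)^{-1}$ have order at most $-2$.

Let $\phi$ be a cutoff with support disjoint from that of $\chi_\alpha$. Choose another such cutoff $\phi_1$, equal to $1$ near $\operatorname{supp}\phi$. Then
$$(1+L)\phi G_\alpha\chi_\alpha=-\phi\Pi\chi_\alpha+(\phi+[L,\phi])\,\phi_1G_\alpha\chi_\alpha.$$
So if all operators $\phi G_\alpha\chi_\alpha$ have order at most $r$, they all have order at most $r-1$. They are therefore smoothing. In particular, $[L,\chi'_\alpha]G_\alpha\chi_\alpha$ is smoothing.

Consequently the tame operator $R=\sum\chi'_\alpha G_\alpha\chi_\alpha^2$ on $E$ satisfies
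$$\Delta R=1-\Sigma,\qquad\Sigma\text{ smoothing}.$$

*Step 3: a self-adjoint reduction.* Put
$$B=\Delta(RR^*+\Sigma^*\Sigma)\Delta.$$
Then $B=1-\Theta$, where $\Theta$ is smoothing and self-adjoint, and $BE\subset\Delta E$.

We claim that $\ker B=\mathcal H$. If $Bu=0$, positivity gives $R^*\Delta u=0$ and $\Sigma\Delta u=0$. The first equation says $u=\Sigma^*u$. Hence $\langle\Delta u,u\rangle=\langle\Sigma\Delta u,u\rangle=0$, so $u\in\mathcal H$. The converse is clear.

The operator $\widetilde B=1-j\Theta j^*$ on $\mathbb E$ therefore has the finite-dimensional kernel $j\mathcal H$. It satisfies $j^*\widetilde B=Bj^*$.

*Step 4: a spectral gap.* Represent $j\Theta j^*$ by a smoothing sequence $\Theta_\nu$. Averaging with the adjoint makes each $\Theta_\nu$ self-adjoint, and each is compact on $L^2$.

List the eigenvalues of $1-\Theta_\nu$ in $[-\frac12,\frac12]$ by increasing absolute value, as $\lambda_{1,\nu},\lambda_{2,\nu},\dots$, with orthonormal eigenvectors $e_{i,\nu}$. When the list ends, continue it with the value $\frac12$.

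If $\lambda_{i,\nu}$ is negligible, then $e_{i,\nu}=(1-\lambda_{i,\nu})^{-1}\Theta_\nu e_{i,\nu}$ is moderate and defines an element of $\ker\widetilde B$. These elements are orthonormal. So this happens only for the indices $i\le k$, for some finite $k\ge0$. By the ultrafilter property, there is $c>0$ with $|\lambda_{k+1,\nu}|\ge\nu^{-c}$ for almost all $\nu$.

Let $v_\nu$ be moderate. Subtract its projection on $e_{1,\nu},\dots,e_{k,\nu}$, obtaining a moderate sequence $v'_\nu$. The equation $(1-\Theta_\nu)u_\nu=v'_\nu$ has a solution with $\|u_\nu\|_0\le\nu^c\|v_\nu\|_0$. Then $u_\nu=v'_\nu+\Theta_\nu u_\nu$ is moderate in all Sobolev norms.

Thus $\mathbb E=\ker\widetilde B+\widetilde B\mathbb E$. Applying $j^*$ gives $E=\mathcal H+BE\subset\mathcal H+\Delta E$. ∎

## 6. Proof of Theorem 1 over a log point

### 6.1. Kähler identities

Give $\mathcal A^{r,s}\otimes\mathcal V^{p,q}$ the bidegree $(r+p,s+q)$, and let $F$ be the decreasing filtration by the first index. By transversality, $\nabla$ preserves $F$. Being real, it also preserves $\overline F$. So $\nabla=D'+D''$, with components of bidegrees $(1,0)$ and $(0,1)$. From $\nabla^2=0$ we get
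$$D'^2=D''^2=D'D''+D''D'=0. \tag{8}$$

Let $\Lambda$ be the adjoint of multiplication by $\omega$. We have Deligne's identities
$$[\Lambda,D'']=-iD'^*,\qquad[\Lambda,D']=iD''^*. \tag{9}$$
They can be checked on the local representatives of §4. There $D'=\delta'+\vartheta^\dagger$ and $D''=\delta''+\vartheta$. Here $\delta'+\delta''$ is the part of the flat connection that preserves the Hodge decomposition, and it is a metric connection. The term $\vartheta$ is the $(1,0)$-part that lowers $p$ by one, and $\vartheta^\dagger$ is its Hermitian conjugate.

On a Kähler manifold, (9) holds for any metric connection and any endomorphism-valued $(1,0)$-form. It is the sum of the usual first-order identity for the connection and a pointwise identity for $\vartheta$ (cf. [Zu, §2], [Si, §§1–2]). So the representatives need not satisfy transversality.

From (8) and (9) it follows formally that $\Delta=2(D''D''^*+D''^*D'')$. Hence $\Delta$ preserves bidegrees. It also commutes with $\omega$, $\Lambda$ and conjugation. Theorem 7 now gives
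$$K\otimes_{\mathbb R}V_m\cong\mathcal H^m=\bigoplus_{p+q=w+m}\mathcal H^{p,q}\cong H^m(E,D''),\qquad\overline{\mathcal H^{p,q}}=\mathcal H^{q,p}. \tag{10}$$

The pointwise Lefschetz isomorphism gives $\omega^j:\mathcal H^{n-j}\cong\mathcal H^{n+j}$. So $\kappa^j$ is bijective after extension of scalars to $K$, and hence over $\mathbb R$. This proves assertion 2.

For nonzero primitive $u\in\mathcal H^{p,q}$ of degree $m\le n$, the pointwise Hodge–Riemann relation gives
$$i^{p-q}(-1)^{m(m-1)/2}\int\omega^{n-m}\wedge S(u\wedge\bar u)=(n-m)!\,\langle u,u\rangle>0.$$
Orthogonality holds by type. By Propositions 4 and 6, the decomposition (10) is thus a Hodge structure over $K_{\mathbb R}$, polarized by $S_m$.

### 6.2. The holomorphic Hodge filtration

Put $\mathrm{Gr}=\bigoplus_p\mathrm{gr}^p_F\mathrm{DR}$, an $\mathcal O_X$-linear complex of vector bundles. The map $\mathrm{DR}\to\mathcal E^\bullet$ is filtered, and $\mathrm{gr}_F\mathcal E^\bullet=(\mathcal E^\bullet,D'')$. So there is a graded map
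$$\epsilon:K\otimes_{\mathbb C}H^m(X,\mathrm{Gr})\to H^m(E,D'').$$

We show that $\epsilon$ is injective. The wedge product and $S$ identify $\mathrm{Gr}$ with $\mathcal Hom(\mathrm{Gr},\Omega^n[-n])$. By §2.1(d), the pairing
$$H^m(X,\mathrm{Gr})\times H^{2n-m}(X,\mathrm{Gr})\to H^n(X,\Omega^n)\cong\mathbb C \tag{11}$$
is perfect. Under $\epsilon$, the pairing $\int S(u\wedge v)$ pulls back to (11) followed by
$$H^n(X,\Omega^n)\to H^{2n}(X,\mathcal A^\bullet)\xrightarrow{\ \int\ }K.$$
This last composite is nonzero. Indeed, $H^n(X,\Omega^n)$ surjects onto $H^{2n}(X,\Omega^\bullet)$, the latter spans $H^{2n}(X,\mathcal A^\bullet)$ by Proposition 4, and $\int\omega^n>0$. So the pulled-back pairing is perfect over $K$, and $\epsilon$ is injective.

By (10), $\dim H^m(X,\mathrm{Gr})\le b_m$. The Hodge–de Rham spectral sequence gives the opposite inequality. Hence it degenerates, and $\epsilon$ is bijective. This gives assertion 1 on the fibre.

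A class in $F^pH^m(X,\mathrm{DR})$ is represented by a closed element of $F^pE$, whose harmonic part also lies in $F^pE$. Since $\epsilon$ is a graded isomorphism, counting dimensions gives
$$F(y_\infty)^p=\bigoplus_{p'\ge p}\mathcal H^{p',\,w+m-p'},\qquad\text{where }F(y)=\iota(y)F. \tag{12}$$
So, for every admissible sequence, $F(y_\infty)$ is a Hodge structure over $K_{\mathbb R}$ polarized by $S_m$.

### 6.3. Positivity

The form $S_m$ is monodromy invariant. Therefore $S_m(\iota(y)u,\iota(y)v)$ is independent of $y$. By (12), $F(y)$ satisfies orthogonality for every $y$.

Let $\mathcal N$ be the set of real $y$ for which $F(y)$ is not a Hodge structure polarized by $S_m$. It is semialgebraic, because $\iota(y)$ is polynomial in $y$.

Suppose positivity fails. Then, for every $r$, the set $\mathcal N$ contains points with $y(\mu)\ge r$ for all $\mu\in P_0$. The infimum of $|y|$ over these points is a semialgebraic function of $r$, so it grows at most polynomially. Hence $\mathcal N$ contains an admissible sequence $y_\nu$.

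Apply (12) to this sequence. The conditions
$$F(y)^p\oplus\overline{F(y)^{w+m+1-p}}=V_{m,\mathbb C}$$
say that certain polynomials in $y$ do not vanish. These polynomials are nonzero at $y_\infty$, and hence at almost all $y_\nu$.

Where they are nonzero, the Hodge form is a Hermitian matrix of rational functions of $y$. Its denominators are products of these polynomials and their conjugates. Its leading principal minors are positive at $y_\infty$, and hence at almost all $y_\nu$. So $y_\nu\notin\mathcal N$ for almost all $\nu$, a contradiction.

This proves positivity. Transversality is proved in the next section over any base.

## 7. An arbitrary base

Let $Y$ be any log space. Assertion 2 can be checked on fibres, so it follows from §6, applied to each connected component of each fibre.

**Degeneration and base change.** We use Deligne's length argument [De]. Fix $o\in Y$, and put $A=\mathcal O_{Y,o}$ and $A_k=A/\mathfrak m^k$. Let $X_k$ be the strict base change of $X$ to $A_k$.

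Since $f$ is proper and flat, there is a bounded complex $M^\bullet$ of finite free $A$-modules that represents $(Rf_*\mathrm{Gr})_o$, and $M^\bullet\otimes A_k$ computes $H^*(X_k,\mathrm{Gr})$. Choose it with zero differential modulo $\mathfrak m$. By §6.2, $M^m$ has rank $b_m$. Applying §2.2 to $X_k$ gives
$$b_m\operatorname{length}A_k=\operatorname{length}H^m(X_k,\mathrm{DR})\le\operatorname{length}H^m(X_k,\mathrm{Gr})\le b_m\operatorname{length}A_k.$$
So equality holds throughout. Hence the spectral sequence of $X_k$ degenerates, and $M^\bullet\otimes A_k$ has zero differential.

By Krull's intersection theorem, $M^\bullet$ has zero differential. Thus $R^mf_*\mathrm{Gr}$ is locally free and commutes with restriction to each $A_k$. Inductively, each differential of the spectral sequence over $A$ is a map of free modules that vanishes modulo every $\mathfrak m^k$. So it is zero.

Any base-change map is now a map of vector bundles that is bijective on fibres. This proves assertion 1. In particular, $F$ is a filtration by subbundles, compatible with restriction to points. Positivity therefore follows from §6.3.

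**Orthogonality.** Since $\kappa$ vanishes in $R^2f_*\mathcal O_X$, its de Rham class lies in $F^1$. So $\kappa^j$ maps $F^pR^{n-j}f_*\mathrm{DR}$ into $F^{p+j}R^{n+j}f_*\mathrm{DR}$. These subbundles have equal rank by (12), so the Lefschetz isomorphisms are filtered isomorphisms.

The Lefschetz decomposition is built from $\kappa$ and the inverses of these isomorphisms, so it respects $F$. For $p+q>w+m$, the classes whose traces define $S_m(F^p,F^q)$ then lie in $F^{n+1}R^{2n}f_*\Omega^\bullet=0$.

**Transversality.** We use the Katz–Oda argument, as in [KNU, 5.1.4]. Let $\widetilde{\mathrm{DR}}$ be the absolute complex $\omega_X^\bullet\otimes H_{\mathcal O}$ modulo the ideal generated by $\omega^2_Y$. Transversality of $H$ gives exact sequences of complexes
$$0\to\omega^1_Y\otimes_{\mathcal O_Y}F^{p-1}\mathrm{DR}[-1]\to F^p\widetilde{\mathrm{DR}}\to F^p\mathrm{DR}\to0.$$
All the sheaves $R^jf_*F^{p-1}\mathrm{DR}$ are locally free. By the projection formula, the connecting map therefore sends $F^pR^mf_*\mathrm{DR}$ to $\omega^1_Y\otimes F^{p-1}R^mf_*\mathrm{DR}$.

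This connecting map is the connection induced by $\mathbb V_m$ through (2). Indeed, the natural map
$$(f^{\log})^{-1}\big[\mathcal O_Y^{\log}\to\mathcal O_Y^{\log}\otimes\omega_Y^1\big]\otimes_{\mathbb R}H_{\mathbb R}\longrightarrow\mathcal O_X^{\log}\otimes\widetilde{\mathrm{DR}}$$
is a quasi-isomorphism on both the subcomplex and the quotient, by §2.1(c). This completes the proof of Theorem 1. ∎

**Proof of Corollary 2.** The assertion is local for the Kummer étale topology of $Y$. Choose a chart $P$ on $Y$. By properness, after shrinking $Y$, one integer $k$ kills the torsion of all the groups $\overline M^{\rm gp}_{X,x}/\overline M^{\rm gp}_{Y,f(x)}$.

After the Kummer étale base change given by $P\subset\frac1kP$, these groups are torsion-free. The morphism is then saturated, by [FN1, Proposition 2.7.1]. For a saturated morphism, the Kummer étale Hodge–de Rham spectral sequence is the pullback of the ordinary one [FN1, Theorem 2.5(3)]. Apply Theorem 1 with $H=\mathbb Z$ and with $\kappa$ the class of the chosen relatively ample line bundle. ∎

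## References

* [CK] E. Cattani, A. Kaplan, *Degenerating variations of Hodge structure*, Astérisque 179–180 (1989), 67–96.
* [CKS] E. Cattani, A. Kaplan, W. Schmid, *Degeneration of Hodge structures*, Ann. of Math. 123 (1986), 457–535.
* [De] P. Deligne, *Théorème de Lefschetz et critères de dégénérescence de suites spectrales*, Publ. Math. IHÉS 35 (1968).
* [Fu] T. Fujisawa, *Limiting mixed Hodge structures on the relative log de Rham cohomology groups of a projective semistable log smooth degeneration*, arXiv:2011.00926.
* [FN1] T. Fujisawa, C. Nakayama, *Geometric polarized log Hodge structures with a base of log rank one*, Kodai Math. J. 43 (2020), 57–83; arXiv:1811.08254.
* [FN2] T. Fujisawa, C. Nakayama, *Geometric polarized log Hodge structures for semistable families*, arXiv:2307.03961.
* [IKN] L. Illusie, K. Kato, C. Nakayama, *Quasi-unipotent logarithmic Riemann–Hilbert correspondences*, J. Math. Sci. Univ. Tokyo 12 (2005), 1–66.
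* [Ka] M. Kashiwara, *The asymptotic behavior of a variation of polarized Hodge structure*, Publ. RIMS 21 (1985), 853–875.
* [KaN] T. Kajiwara, C. Nakayama, *Higher direct images of local systems in log Betti cohomology*, J. Math. Sci. Univ. Tokyo 15 (2008), 291–323.
* [KMN] K. Kato, T. Matsubara, C. Nakayama, *Log $C^\infty$-functions and degenerations of Hodge structures*, Adv. Stud. Pure Math. 36 (2002).
* [KNU] K. Kato, C. Nakayama, S. Usui, *Classifying spaces of degenerating mixed Hodge structures, VI: Log real analytic functions and log $C^\infty$ functions*, arXiv:2304.11303.
* [KU] K. Kato, S. Usui, *Classifying Spaces of Degenerating Polarized Hodge Structures*, Ann. of Math. Studies 169, 2009.
* [NO] C. Nakayama, A. Ogus, *Relative rounding in toric and logarithmic geometry*, Geom. Topol. 14 (2010), 2189–2241.
* [Og] A. Ogus, *Lectures on Logarithmic Algebraic Geometry*, Cambridge University Press, 2018.
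* [RR] J.-P. Ramis, G. Ruget, *Complexe dualisant et théorèmes de dualité en géométrie analytique complexe*, Publ. Math. IHÉS 38 (1970), 77–91.
* [Si] C. Simpson, *Higgs bundles and local systems*, Publ. Math. IHÉS 75 (1992), 5–95.
* [Ts1] T. Tsuji, *Saturated morphisms of logarithmic schemes*, Tunisian J. Math. 1 (2019), 185–220.
* [Ts2] T. Tsuji, *Poincaré duality for logarithmic crystalline cohomology*, Compositio Math. 118 (1999), 11–41.
* [TV] T. Todorov, H. Vernaeve, *Full algebra of generalized functions and non-standard asymptotic analysis*, arXiv:0712.2603.
* [Zu] S. Zucker, *Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincaré metric*, Ann. of Math. 109 (1979), 415–476.
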